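# Privacy amplification by Reed–Muller codes: tight exponents against quantum side information, with applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study privacy amplification in which the random hash function is replaced by a fixed matrix, the generator matrix of a Reed–Muller code. For every binary i.i.d. source with finite-dimensional quantum side information, we show that this matrix produces a secure key at every rate below the conditional entropy. We also determine the exponent of the eavesdropper's $L_1$ distinguishability. It is the minimum distance of the code times a single-letter constant. The proof is based on smoothing of the Rényi entropy of order 2. As a consequence, Reed–Muller codes attain the Holevo capacity of every binary-input symmetric classical-quantum channel under the block error criterion, again with an exact exponent. The result is applied to the wire-tap channel and to entanglement transmission.

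## I. Introduction

Universal hashing extracts a secret key from $n$ copies of a source at any rate below the conditional entropy $H(A|E)$ [1], [2]. A direct evaluation of the collision probability reaches only the Rényi entropy of order 2. In the analysis of Hayashi [3], a small heavy part of the distribution is removed first, and the order-2 evaluation is applied to the remainder. This smoothing reaches the optimal rate. Without side information and at high rates, it also gives the tight exponent of the $L_1$ distance for fully random hashing.

That argument averages over a random seed. Here we ask whether one fixed algebraic matrix, chosen from the length and the rate alone, works for all sources. Reed–Muller (RM) codes are the natural candidates. By the duality between privacy amplification and channel coding [4], the question is equivalent to whether RM codes attain the Holevo capacity of symmetric classical-quantum channels with vanishing block error probability. Mandal and Pfister [5] obtained vanishing bit error probability and left the block error problem open. We answer both questions affirmatively and find the exact exponents.

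In Section III, we prove a weak estimate: below capacity, the whole codeword can be guessed with probability $2^{-o(n)}$, with a quantitative $o(n)$ term.

In Section IV, we prove the main theorem (Theorem 1). The weak estimate is converted into a smoothing of the *hashed* state. We also split off a small amount of entropy from the source. In the order-2 evaluation, this part damps all Fourier coefficients of large weight, and so it takes over the role of the seed.

In Section V, we derive the channel coding theorem (Theorem 2). In Section VI, we treat the wire-tap channel and quantum RM codes (Theorems 3 and 4). Three lemmas are proved in the appendices.

### Relation with earlier work

For classical channels, RM codes were shown to attain capacity by Kudekar et al. [6] in the erasure case. For binary-input symmetric channels, Reeves and Pfister [7] treated the bit error and Abbe and Sandon [8] the block error. By duality, these results cover the sources whose dual channel is classical. That class does not contain even a biased coin without side information. For the biased coin, Pathegama and Barg [9] showed that RM codes work up to the Rényi entropy of order 2. This gives strong secrecy on binary symmetric wire-tap channels at a rate below the secrecy capacity. For classical-quantum channels, the result of [5] allows $2^{o(\sqrt{\log n})}$ of the $n$ bits to be decoded together.

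Several tools below come from these works. Improving a weak bit estimate with subspaces, and then using the weight distribution, is the strategy of [8]. The use of a level-$k$ inequality in this improvement follows [10], and orthogonal decompositions of quantum observables were applied to RM codes in [5].

The last step of [8] estimates all bits and forms a list around the result. It does not carry over to quantum outputs, because the bit measurements disturb each other. Section IV supplies a replacement for this step. We are not aware of an earlier proof of Theorems 1–4, or of the exponent in Theorem 2 even for classical channels.

## II. Preliminaries

Logarithms have base 2 and all Hilbert spaces are finite-dimensional. The symbols $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ denote the operator (or vector), trace and Hilbert–Schmidt norms. Implicit constants may depend on the source or channel and on the limiting rate.

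### A. Reed–Muller codes

The code $\mathrm{RM}(m,r)$ consists of the evaluation vectors of polynomials of degree at most $r$ on $\mathbb F_2^m$. It has length $n=2^m$, dimension $k=\binom m{\le r}$ and minimum distance $d=2^{m-r}$. Its dual is $\mathrm{RM}(m,m-r-1)$, and it is invariant under translations of $\mathbb F_2^m$.

By *RM codes of rate $R\in(0,1)$* we mean a sequence $C=\mathrm{RM}(m,r_m)$ with $k/n\to R$. Let $\Phi$ be the standard normal distribution function. The central limit theorem gives
$$\frac{2r-m}{\sqrt m}\to\Phi^{-1}(R),\qquad d=n^{1/2+o(1)}. \tag{1}$$
Let $|c|$ be the Hamming weight of $c$, and let $N(w)$ be the number of codewords of weight at most $w$. The next lemma is proved in Appendix A by the method of [11], [12].

**Lemma 1.** *Fix $z\in(0,1)$. Let $w_*=w_*(m)\ge2d$ satisfy $\log(n/w_*)/\sqrt{m\log m}\to\infty$. For RM codes of rate $R$ and large $m$,*
$$N(w)\le 2^{w/m}\quad(d\le w\le w_*), \tag{2}$$
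$$\sum_{c\in C:\ v<|c|\le w_*}z^{|c|}\le z^{v/2}\quad(v\ge 2d), \tag{3}$$
$$\sum_{c\in C:\ 0<|c|\le w_*}z^{|c|}\le z^{d}\,2^{O(m^4)}. \tag{4}$$

### B. Sources and symmetric channels

A *source* is a state $\sum_{a\in\mathbb F_2}|a\rangle\langle a|\otimes\rho_a$ on $AE$. We restrict $E$ to the support of $\rho:=\rho_0+\rho_1$. A *symmetric channel* is a map $x\mapsto\sigma_x=Z^x\sigma Z^x$ on $\mathbb F_2$, where $\sigma$ is a state and $Z$ is a Hermitian unitary on a system $B$. Its Holevo capacity is
$$\chi=H\Bigl(\frac{\sigma_0+\sigma_1}2\Bigr)-H(\sigma).$$
Classical symmetric channels are the case of diagonal $\sigma$ and a permutation matrix $Z$.

A source and a symmetric channel are *dual* [4] if some purification $|\psi\rangle_{BE}$ of $\sigma$ satisfies
$$\rho_a=\mathrm{Tr}_B\,Q_a|\psi\rangle\langle\psi|,\qquad Q_a:=\tfrac12(I+(-1)^aZ).$$
Every symmetric channel has a dual source by this formula. Every source has a dual channel: purify each $\rho_a$ to a vector $|\varphi_a\rangle$, put $|\psi\rangle=\sum_a|a\rangle|\varphi_a\rangle$, and let $Z|a\rangle=(-1)^a|a\rangle$.

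Since the vectors $Q_a|\psi\rangle$ are pure, $H(AE)=H((\sigma_0+\sigma_1)/2)$. Also $H(E)=H(\sigma)$. Hence $H(A|E)=\chi$.

For an invertible state $\tau$, define the norm of order 2 by
$$\|\Gamma\|_{2,\tau}:=\|\tau^{-1/4}\Gamma\tau^{-1/4}\|_2 .$$
It is multiplicative under tensor products, and Hölder's inequality gives $\|\Gamma\|_1\le\|\Gamma\|_{2,\tau}$. In a Schmidt basis of $|\psi\rangle$, the operators $\rho$ and $\rho_0-\rho_1$ are the transposes of $\sigma$ and $\sqrt\sigma Z\sqrt\sigma$. Our two exponents are given by
$$\beta:=\|\rho_0-\rho_1\|_1,\qquad \alpha:=\|\rho_0-\rho_1\|_{2,\rho}^2=\mathrm{Tr}\sqrt{\sigma_0}\sqrt{\sigma_1}. \tag{5}$$
Both are less than 1 when $\chi>0$.

### C. Fourier expansion of the hashed state

Let $G$ be a $k\times n$ generator matrix of a linear code $C$, and let the key be $GA^n$. Put
$$P_s:=\sum_{a:\,Ga=s}\bigotimes_iQ_{a_i},\qquad Z^c:=\bigotimes_iZ^{c_i},\qquad |\Psi\rangle:=|\psi\rangle^{\otimes n}.$$
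When the key equals $s$, Eve holds the subnormalized state $\omega_s=\mathrm{Tr}_{B^n}P_s|\Psi\rangle\langle\Psi|$. Her distinguishability is
$$d_1(C):=\sum_s\|\omega_s-2^{-k}\rho^{\otimes n}\|_1 .$$
For $c=uG$, write $e_c(s):=(-1)^{u\cdot s}$. Then $Z^c=\sum_se_c(s)P_s$, and therefore
$$\omega_s=2^{-k}\sum_{c\in C}e_c(s)\hat\rho_c,\qquad \hat\rho_c:=\bigotimes_i\bigl(\rho_0+(-1)^{c_i}\rho_1\bigr).$$

For a family $\Gamma=(\Gamma_c)_{c\in C}$ of Hermitian operators, define
$$\nu(\Gamma):=2^{-k}\sum_s\Bigl\|\sum_ce_c(s)\Gamma_c\Bigr\|_1 .$$
When a range of $c$ is indicated, the other members are set to zero. Thus $d_1(C)=\nu(\hat\rho_c:c\ne0)$. Fourier inversion, the triangle inequality and Parseval's identity give
$$\max_c\|\Gamma_c\|_1\le\nu(\Gamma)\le\sum_c\|\Gamma_c\|_1,\qquad \nu(\Gamma)^2\le\sum_c\|\Gamma_c\|_{2,\tau}^2 . \tag{6}$$

An *instrument* is a family of completely positive maps whose sum preserves the trace. For any instrument $(\mathcal D_b)_{b\in\mathbb F_2^n}$, the map
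$$\Gamma_c\mapsto\sum_b(-1)^{b\cdot c}\,\mathcal D_b(\Gamma_c) \tag{7}$$
does not increase $\nu$. Indeed, $(-1)^{b\cdot c}e_c(s)=e_c(s+Gb)$, and $\sum_b\|\mathcal D_b(X)\|_1\le\|X\|_1$ for Hermitian $X$.

### D. Orthogonal decomposition of operators

Let $\theta=\bigotimes_j\theta_j$ be an invertible product state. We use the inner product $\mathrm{Tr}\,\theta X^*Y$ and denote its norm by $\|X\|_\theta$. The maps
$$\mathcal E_j(X):=I_j\otimes\mathrm{Tr}_j(\theta_jX)$$
are commuting orthogonal projections, and they commute with taking adjoints. Hence every operator has the orthogonal (Efron–Stein) decomposition
$$X=\sum_SX_S,\qquad X_S:=\prod_{j\in S}(\mathrm{id}-\mathcal E_j)\prod_{j\notin S}\mathcal E_j\,(X).$$
The component $X_S$ acts only on the sites in $S$, and $X_\emptyset=(\mathrm{Tr}\,\theta X)I$. The following level-$t$ inequality is proved in Appendix B.

**Lemma 2.** *Suppose that $\theta_j\ge\lambda I$ for all $j$, that $0\le X\le I$, and that $\mathrm{Tr}\,\theta X\le\epsilon$. Then*
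$$\sum_{|S|\le t}\|X_S\|_\theta^2\le(6/\lambda)^t\epsilon^{3/2}.$$

## III. Guessing a Reed–Muller codeword

### A. Main result of this section

**Proposition 1.** *Consider a symmetric channel with invertible $\sigma$, and RM codes of rate $R<\chi$. There is a constant $c_1>0$ such that, for large $m$, a uniformly chosen codeword can be guessed from $B^n$ with probability at least $2^{-n2^{-\ell}}$, where $\ell:=c_1\sqrt m\log m$.*

We use the known fact that a classical variable $X$ can be guessed from a quantum system $B$ with probability $2^{-H_{\min}(X|B)}\ge2^{-H(X|B)}$ [13], [14].

### B. Non-asymptotic evaluation

Fix the degree $r$, and let $\lambda$ be the least eigenvalue of $\sigma$. For $\mathrm{RM}(i,r)$, consider measurements that estimate $f(0)$ from the outputs at the nonzero points of $\mathbb F_2^i$. Let $\epsilon_i$ be the smallest possible error probability, maximized over codewords $f$.

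This equals the smallest average error probability. To see this, conjugate a measurement by $Z^g$, add $g(0)$ to its outcome, and average over codewords $g$. The resulting measurement has the same error probability for every codeword.

**Lemma 3.** *(a) If $\mathrm{RM}(i,r)$ has rate at most $R'$, then $\epsilon_i\le1-2^{\chi-R'-1}$.*

*(b) If $\epsilon_i<1/2$, then $\epsilon_{i+j}\le2^{-j}(1/2-\epsilon_i)^{-2}$.*

*(c) For every integer $t\ge1$, we have $\epsilon_{i+1}\le4(6/\lambda)^t\epsilon_i^{3/2}+4\epsilon_i/t$.*

*Proof.* (a) Let $f$ be uniform, and let $B_{-0}$ denote the outputs at the nonzero points. The joint entropy of all outputs is at most $2^i(H(\sigma)+R')$. The chain rule, strong subadditivity and translation invariance give
$$H(B_0|B_{-0})\le H(\sigma)+R'.$$
Since $H(B_0)=H(\sigma)+\chi$, data processing yields
$$I(f(0);B_{-0})\ge I(B_0;B_{-0})\ge\chi-R'.$$
The bound on the guessing probability now proves (a).

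(b), (c) Let $V$ be a uniformly random $i$-dimensional linear subspace of $\mathbb F_2^{i+j}$. The restriction of a codeword to $V$ belongs to a copy of $\mathrm{RM}(i,r)$. Take an optimal measurement on $V\setminus\{0\}$, and let $M_V$ be its operator for the outcome 1. We measure the single observable $\mathrm E_VM_V$ and answer 1 when the result exceeds $1/2$.

Fix a codeword $f$, and let $\theta$ be its output state. Put $X_V=M_V$ if $f(0)=0$, and $X_V=I-M_V$ otherwise. Then $0\le X_V\le I$ and
$$\|X_V\|_\theta^2\le\mathrm{Tr}\,\theta X_V\le\epsilon_i .$$
An error can occur only if the observable $\bar X:=\mathrm E_VX_V$ takes a value at least $1/2$.

The component $(X_V)_S$ vanishes unless $S\subset V\setminus\{0\}$. A set $S$ of nonzero vectors has rank at least $\log(|S|+1)$, so that $\Pr\{S\subset V\}\le(|S|+1)^{-j}$. The Cauchy–Schwarz inequality gives
$$\|\bar X_S\|_\theta^2\le(|S|+1)^{-j}\,\mathrm E_V\|(X_V)_S\|_\theta^2 . \tag{8}$$
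Thus $\bar X$ has mean at most $\epsilon_i$ and variance at most $2^{-j}$. Chebyshev's inequality proves (b).

For $j=1$, we sum (8) over $S$ and apply Lemma 2 to the terms with $|S|\le t$. We obtain
$$\|\bar X\|_\theta^2\le(6/\lambda)^t\epsilon_i^{3/2}+\epsilon_i/t .$$
The error probability is at most $4\|\bar X\|^2_\theta$, which proves (c). ∎

### C. Asymptotic evaluation

*Proof of Proposition 1.* Choose $a>0$ with $\Phi(\Phi^{-1}(R)+2a)<\chi$, and put $u=\lfloor a\sqrt m\rfloor$. By (1), the rate of $\mathrm{RM}(m-2u,r)$ converges to a number below $\chi$. Parts (a) and (b) of Lemma 3 give $\epsilon_{m-u}=O(2^{-u})$.

Put $t=\lfloor u/(4\log(6/\lambda))\rfloor=\Theta(\sqrt m)$. For large $m$, every $\epsilon\le\epsilon_{m-u}$ satisfies $(6/\lambda)^t\sqrt\epsilon\le1/t$. By part (c) and induction, $\epsilon_{i+1}\le8\epsilon_i/t$ for $m-u\le i<m$. Therefore
$$\epsilon_m\le(8/t)^u=2^{-\Omega(\sqrt m\log m)}.$$
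Let $h$ be the binary entropy function. Subadditivity, translation invariance and Fano's inequality give
$$H(f|B^n)\le\sum_xH(f(x)|B^n)\le nh(\epsilon_m)\le n2^{-\ell}$$
for a suitable $c_1$. The bound on the guessing probability completes the proof. ∎

## IV. Privacy amplification by Reed–Muller codes

### A. Main result of this section

**Theorem 1.** *For every source, RM codes of rate $R<H(A|E)$ satisfy*
$$\beta^{d}\le d_1(C)\le\beta^{d}\,2^{O(m^4)},\qquad \beta=\|\rho_0-\rho_1\|_1 . \tag{9}$$
*In particular, if $\beta>0$, then*
$$\lim_{m\to\infty}\frac{-1}{d}\log d_1(C)=\log\frac1\beta .$$

No rate above $H(A|E)$ is attainable by any hash function [2]. Since $d=n^{1/2+o(1)}$, the factor $2^{O(m^4)}$ is negligible in the exponent.

The converse part of (9) follows from the first inequality in (6), because a codeword of minimum weight has $\|\hat\rho_c\|_1=\beta^d$. The direct part rests on the following proposition.

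**Proposition 2.** *Under the assumptions of Theorem 1,*
$$\nu(\hat\rho_c:|c|>n^{3/4})\le2^{-\Omega(n^{3/4})}.$$

### B. Non-asymptotic evaluation

We need two lemmas. The first one represents the source by two independent sources, one of which carries almost all the entropy. It is proved in Appendix C.

**Lemma 4 (splitting).** *Suppose that $H(A|E)>R>0$. There are sources $(\rho'_a)$ on $A'E'$ and $(\rho''_a)$ on $A''E''$, and an instrument $(\mathcal D_0,\mathcal D_1)$ from $E'E''$ to $E$, with the following properties.*

1. *$H(A'|E')>R$, and the first source has a dual channel with an invertible state $\sigma'$.*
2. *$\gamma:=\|\rho''_0-\rho''_1\|_{2,\rho''}$ lies in $(0,1)$.*
3. *For both signs, $\rho_0\pm\rho_1=(\mathcal D_0\pm\mathcal D_1)\bigl[(\rho'_0\pm\rho'_1)\otimes(\rho''_0\pm\rho''_1)\bigr]$.*

The second lemma performs the smoothing. In [3], the heavy part is cut off at a threshold for the source probabilities. The hashed state has no such product structure, so we construct the cutoff from a guessing measurement and a polynomial. Polynomials of this kind go back to [15], and were used for quantum concentration bounds in [16].

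**Lemma 5 (smoothing).** *Consider a symmetric channel with invertible $\sigma$ and $D=\dim B$. Let $C$ be any linear code whose codewords can be guessed with average probability at least $2^{-\Delta}$. For all integers $1\le J<n$ and $L\ge1$, there is an operator $T$ on $B^n$ such that*
$$\|(T-I)|\Psi\rangle\|\le2^{\Delta+1}n^Je^{-2L\sqrt{J/n}}, \tag{10}$$
$$\max_s\|P_sT\|\le2^{-k/2}\,2^{\Delta}(4Dn)^{J+L}. \tag{11}$$

*Proof.* Let $(M_c)$ be the guessing measurement, and put $M=2^{-k}\sum_cZ^cM_cZ^c$ and $\theta=\sigma^{\otimes n}$. Then
$$\mu:=\mathrm{Tr}\,\theta M\ge2^{-\Delta},\qquad \sum_cZ^cMZ^c=I .$$
The second relation says that $P_sMP_s=2^{-k}P_s$. Write $[X]:=\max_s\|P_sX\|$. Since $M^2\le M$, we have $[M]\le2^{-k/2}$.

Let $q$ be the Chebyshev polynomial of degree $L$ for the interval $[J,n]$, normalized by $q(0)=1$. Its roots lie in $[J,n]$, and on this interval
$$|q|\le2\Bigl(\frac{1-\sqrt{J/n}}{1+\sqrt{J/n}}\Bigr)^L\le2e^{-2L\sqrt{J/n}}.$$
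Put $p(x)=q(x)\prod_{i=1}^J(1-x/i)$. Then $p(0)=1$, and $|p(x)|\le2n^Je^{-2L\sqrt{J/n}}$ for $x=1,\dots,n$.

The map $\mathcal L:=\sum_j(\mathrm{id}-\mathcal E_j)$ multiplies the component $X_S$ by $|S|$. We define
$$T:=\mu^{-1}p(\mathcal L)(M)=I+\mu^{-1}\sum_{S\neq\emptyset}p(|S|)M_S .$$
We have $\|X|\Psi\rangle\|=\|X\|_\theta$ for every $X$, and $\|M\|_\theta\le1$. Orthogonality of the components gives (10).

Next, let $F$ be a contraction on site $j$, and let $g_j$ be the $j$-th column of $G$. Then $P_sFP_{s'}=0$ unless $s'\in\{s,s+g_j\}$. Hence $[FXF^*]\le2[X]$. For the spectral decomposition $\sigma=\sum_a\lambda_a|a\rangle\langle a|$ on site $j$, we have
$$\mathcal E_j(X)=\sum_{a,b}\lambda_a|b\rangle\langle a|X|a\rangle\langle b|,$$
and so $[\mathcal E_j(X)]\le2D[X]$.

The map $p(\mathcal L)$ is a product of $J+L$ factors $\mathrm{id}-\mathcal L/x$ with $x\ge1$. Each factor multiplies $[\,\cdot\,]$ by at most $1+n+2Dn\le4Dn$. This proves (11). ∎

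### C. Asymptotic evaluation

*Proof of Proposition 2.* Apply Lemma 4, and mark the objects belonging to the two sources by primes. Apply Proposition 1 to the dual channel of the first source. With the resulting $\ell$, choose
$$J=\Delta=\lceil n2^{-\ell}\rceil,\qquad L=\lceil2m\sqrt{nJ}\rceil,\qquad w_1=n^{3/4},\qquad w_2=n2^{-\ell/3}.$$
Both $J$ and $w_2$ are $n^{1-o(1)}$, and Lemma 1 applies with $w_*=w_2$. For large $m$, Lemma 5 provides an operator $T$ with
$$\|(T-I)|\Psi'\rangle\|\le2^{-J},\qquad T^*P'_sT\le2^{-k}K\,I, \tag{12}$$
where $\log K=O(m^2n2^{-\ell/2})=o(w_2)$.

Put $|\tilde\Psi\rangle=T|\Psi'\rangle$, whose norm is at most 2. The smoothed hashed state and its Fourier coefficients are
$$\tilde\omega_s:=\mathrm{Tr}_{B'^n}P'_s|\tilde\Psi\rangle\langle\tilde\Psi|,\qquad \tilde\rho_c:=\sum_se_c(s)\tilde\omega_s .$$
The first part of (12) gives
$$\nu(\hat\rho'_c-\tilde\rho_c:c\in C)=\sum_s\|\omega'_s-\tilde\omega_s\|_1\le3\cdot2^{-J}. \tag{13}$$
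The second part gives $\tilde\omega_s\le2^{-k}K\tau$, where $\tau=\rho'^{\otimes n}$. Hence $\|\tilde\omega_s\|_{2,\tau}^2\le2^{-k}K\,\mathrm{Tr}\,\tilde\omega_s$. By Parseval's identity, we obtain the order-2 bound
$$\sum_c\|\tilde\rho_c\|_{2,\tau}^2=2^k\sum_s\|\tilde\omega_s\|^2_{2,\tau}\le4K. \tag{14}$$

By property 3 of Lemma 4, the family $\hat\rho_c$ is the image of $\hat\rho'_c\otimes\hat\rho''_c$ under a map of the form (7). Tensoring with $\hat\rho''_c$ is also of that form. Therefore
$$\begin{aligned}\nu(\hat\rho_c:|c|>w_1)\le{}&\nu(\hat\rho'_c-\tilde\rho_c:|c|>w_1)\\&+\nu(\tilde\rho_c\otimes\hat\rho''_c:w_1<|c|\le w_2)\\&+\nu(\tilde\rho_c\otimes\hat\rho''_c:|c|>w_2).\end{aligned} \tag{15}$$

For the first term, start from the full family in (13) and remove the $N(w_1)$ members of weight at most $w_1$. By (6), each of them has trace norm at most $3\cdot2^{-J}$. By (2), the first term is thus at most
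$$3\cdot2^{-J}(1+N(w_1))\le2^{-J/2}.$$

For the second term, we use $\|\tilde\rho_c\|_1\le4$ and $\|\hat\rho''_c\|_1\le\gamma^{|c|}$. By (6) and (3), this term is at most $4\gamma^{w_1/2}$.

For the third term, we use the last inequality of (6) with the state $\tau\otimes\rho''^{\otimes n}$. By (14), the square of this term is at most
$$\sum_{|c|>w_2}\gamma^{2|c|}\|\tilde\rho_c\|^2_{2,\tau}\le4K\gamma^{2w_2}\le\gamma^{w_2}.$$
Each of the three terms is $2^{-\Omega(n^{3/4})}$. ∎

*Proof of Theorem 1.* Only the direct part remains. If $\beta=0$, then $\hat\rho_c=0$ for $c\ne0$, and $d_1(C)=0$. Otherwise (6), (4) and Proposition 2 give
$$d_1(C)\le\sum_{0<|c|\le n^{3/4}}\beta^{|c|}+2^{-\Omega(n^{3/4})}\le\beta^d2^{O(m^4)},$$
where we used $d=o(n^{3/4})$. ∎

### D. Comparison with the evaluation without smoothing

Applying the last inequality of (6) directly gives $d_1(C)^2\le\sum_{c\ne0}\alpha^{|c|}$. By the MacWilliams identity, this sum is at least $2^{k-n}(1+\alpha)^n-1$. The direct evaluation is therefore useless for every linear code of rate above $1-\log(1+\alpha)$, which is the conditional Rényi entropy of order 2.

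For example, take a coin with probabilities $0.2$ and $0.8$ and no side information. The order-2 threshold, attained by RM codes in [9], is $0.556$ bits. Theorem 1 reaches the Shannon entropy, $0.722$ bits, and gives $d_1(C)=0.6^{\,d(1+o(1))}$ throughout this range.

## V. Classical-quantum channel coding

Let $P_e(C)$ be the minimum average block error probability of $C$, where arbitrary measurements on $B^n$ are allowed.

**Theorem 2.** *For every symmetric channel, RM codes of rate $R<\chi$ satisfy*
$$P_e(C)\le\alpha^d\,2^{O(m^4)},\qquad\alpha=\mathrm{Tr}\sqrt{\sigma_0}\sqrt{\sigma_1}.$$
*The same bound holds for the maximal error probability. If $\alpha>0$, then*
$$\lim_{m\to\infty}\frac{-1}d\log P_e(C)=\log\frac1\alpha .$$

If $\alpha=0$, the two output states are orthogonal and the statement is trivial. We assume $\alpha>0$.

### A. Direct part

For the dual source, put
$$\omega=\sum_s|s\rangle\langle s|\otimes\omega_s,\qquad \tau=2^{-k}I\otimes\rho^{\otimes n},\qquad F=\|\sqrt\omega\sqrt\tau\|_1 .$$
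We first recall how a decoder is obtained from secrecy (cf. [4], [13]). By Uhlmann's theorem, there are unitaries $V_s$ on $B^n$ with
$$\langle\Psi|V_sP_s|\Psi\rangle=\bigl\|\sqrt{\omega_s}\sqrt{\rho^{\otimes n}}\bigr\|_1 .$$
Put $W=\sum_sV_sP_s$ and $M_c=2^{-k}Z^cW^*WZ^c$. These operators form a measurement, because $\sum_cM_c=\sum_sP_sW^*WP_s=I$. Every codeword is decoded correctly with probability
$$2^{-k}\|W|\Psi\rangle\|^2\ge2^{-k}|\langle\Psi|W|\Psi\rangle|^2=F^2 .$$

Now write $\omega-\tau=\Gamma+\Gamma'$, where $\Gamma$ collects the Fourier terms with $0<|c|\le n^{3/4}$. Parseval's identity, (5), (4) and Proposition 2 give
$$\|\Gamma\|_{2,\tau}^2=\sum_{0<|c|\le n^{3/4}}\alpha^{|c|}\le\alpha^d2^{O(m^4)},\qquad\|\Gamma'\|_1\le2^{-\Omega(n^{3/4})}. \tag{16}$$

There is an orthonormal basis in which the diagonal entries $p_i$ of $\omega$ and $q_i$ of $\tau$ satisfy $F=\sum_i\sqrt{p_iq_i}$ [17]. Let $a_i$ and $b_i$ be the diagonal entries of $\Gamma$ and $\Gamma'$ in this basis. Distinguishing the cases $|a_i|\ge|b_i|$ and $|a_i|<|b_i|$, we find
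$$(\sqrt{p_i}-\sqrt{q_i})^2\le\min\Bigl\{\frac{(a_i+b_i)^2}{q_i},\,|a_i+b_i|\Bigr\}\le\frac{4a_i^2}{q_i}+2|b_i| .$$
Let $Y$ be the diagonal operator with entries $a_i/q_i$, and put $v=\sum_ia_i^2/q_i$. Two applications of the Cauchy–Schwarz inequality give
$$v=\mathrm{Tr}\,Y\Gamma\le\|\tau^{1/4}Y\tau^{1/4}\|_2\|\Gamma\|_{2,\tau}\le\sqrt{\mathrm{Tr}\,\tau Y^2}\,\|\Gamma\|_{2,\tau}=\sqrt v\,\|\Gamma\|_{2,\tau}.$$
Therefore
$$1-F^2\le2(1-F)=\sum_i(\sqrt{p_i}-\sqrt{q_i})^2\le4\|\Gamma\|^2_{2,\tau}+2\|\Gamma'\|_1 .$$
Together with (16), this proves the upper bound. ∎

### B. Converse part

Fix a codeword $c_*$ of weight $d$, and reveal to the receiver the pair $\{c,c+c_*\}$ that contains the transmitted word. The remaining task is unitarily equivalent to discriminating $\sigma_0^{\otimes d}$ from $\sigma_1^{\otimes d}$ with equal priors. By the lower bound of Nussbaum and Szkoła [18], its error probability is at least
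$$\Bigl(\inf_{0<s<1}\mathrm{Tr}\,\sigma_0^{1-s}\sigma_1^s\Bigr)^d2^{-o(d)}.$$
The function of $s$ is convex, and conjugation by $Z$ shows that it is symmetric about $1/2$. Hence the infimum equals $\alpha$. ∎

## VI. The wire-tap channel and quantum codes

### A. Wire-tap channel with nested Reed–Muller codes

Let $x\mapsto W^B_x$ and $x\mapsto W^E_x$ be binary-input classical-quantum channels, which need not be symmetric. Let $I_B$ and $I_E$ be their Holevo informations for the uniform input, and put
$$\alpha_B=\mathrm{Tr}\sqrt{W^B_0}\sqrt{W^B_1},\qquad\beta_E=\tfrac12\|W^E_0-W^E_1\|_1,\qquad\bar W=\tfrac12(W_0^E+W_1^E).$$
Take RM codes $C_2\subset C_1$ whose rates satisfy
$$I_E<R_2<R_1<I_B. \tag{17}$$

For a shift $t\in\mathbb F_2^n$, the message is a uniformly chosen coset $K$ of $C_2$ in $t+C_1$. Alice sends a uniformly chosen word $x\in K$, and we denote Eve's state by $W^E_K$. Let $\epsilon(t)$ be Bob's minimum error probability for decoding $x$, and put
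$$\delta(t):=\mathrm E_K\|W_K^E-\bar W^{\otimes n}\|_1 .$$
The joint state of the message and Eve is at $L_1$ distance $\delta(t)$ from a product state.

**Theorem 3.** *Let $d_B$ and $d_E$ be the minimum distances of $C_1$ and $C_2^\perp$. Under (17), there are shifts $t$ such that*
$$\epsilon(t)\le\alpha_B^{d_B}2^{O(m^4)},\qquad\delta(t)\le\beta_E^{d_E}2^{O(m^4)}.$$
*If both channels are symmetric, one may take $t=0$.*

*Proof.* Let $t$ be uniform. The channel
$$x\mapsto\tfrac12\sum_{b\in\mathbb F_2}|b\rangle\langle b|\otimes W^B_{x+b}$$
is symmetric under the flip of $b$. It has capacity $I_B$ and parameter $\alpha_B$. The error probability of $C_1$ on this channel is $\mathrm E_t\epsilon(t)$, so Theorem 2 bounds this expectation.

Next, consider the source $\rho_a=W^E_a/2$. It has $H(A|E)=1-I_E>1-R_2$ and parameter $\beta_E$. The fibers of a generator matrix of $C_2^\perp$ are the cosets of $C_2$. Hence $\mathrm E_t\delta(t)=d_1(C_2^\perp)$, which is bounded by Theorem 1.

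By Markov's inequality, some $t$ makes both quantities at most three times their expectations. For symmetric channels, neither quantity depends on $t$. ∎

Thus nested RM codes attain the rate $I_B-I_E$. For degraded pairs of symmetric channels, including pairs of binary symmetric channels, this is the secrecy capacity [19], [20]. Since $n\delta(t)\to0$, continuity of the conditional entropy shows that Eve's total mutual information also tends to zero.

### B. Entanglement transmission

Consider a quantum channel with qubit input and isometric extension $|x\rangle\mapsto|\varphi_x\rangle_{BE}$. Let $W_x^B$ and $W^E_x$ be the marginals of $|\varphi_x\rangle$. Since $H(W^B_x)=H(W^E_x)$, the difference $I_B-I_E$ is the coherent information of the maximally mixed input.

For $t,z\in\mathbb F_2^n$, the vectors
$$|C_2|^{-1/2}\sum_{x\in K}(-1)^{z\cdot x}|x\rangle,\qquad K\subset t+C_1,$$
span a Pauli translate of the quantum RM code [21] of rate $R_1-R_2$.

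**Theorem 4.** *Under (17), there are $t$, $z$ and a recovery operation for which this code has entanglement fidelity at least $1-2^{-n^{1/2-o(1)}}$. Hence quantum RM codes attain the coherent information of the maximally mixed input on every channel with qubit input.*

*Proof.* We run the wire-tap code coherently, as in Devetak's argument [20]. Take $t$ from Theorem 3, with decoder $(M_y)$ and errors $\epsilon$ and $\delta$. Alice sends half of a maximally entangled state on the code space, and Bob applies the isometry $\sum_y\sqrt{M_y}\otimes|y\rangle$. Let $K(x)$ be the coset of $x$, stored in the reference system. We compare the resulting state with an ideal one:
$$|\Theta_z\rangle=|C_1|^{-1/2}\sum_{x,y\in t+C_1}(-1)^{z\cdot x}|K(x)\rangle\sqrt{M_y}|\varphi_x\rangle|y\rangle,$$
$$|\Theta'_z\rangle=|C_1|^{-1/2}\sum_{x\in t+C_1}(-1)^{z\cdot x}|K(x)\rangle|\varphi_x\rangle|x\rangle .$$
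Averaging over uniform $z$ removes the cross terms, so that
$$\mathrm E_z\langle\Theta'_z|\Theta_z\rangle=\mathrm E_x\langle\varphi_x|\sqrt{M_x}|\varphi_x\rangle\ge1-\epsilon .$$
For some $z$, the two states are therefore at $L_1$ distance at most $2\sqrt{2\epsilon}$.

In $\Theta'_z$, the reference system and $E^n$ are at distance $\delta$ from the product of the maximally mixed state and $\bar W^{\otimes n}$. In $\Theta_z$, this distance is at most $\eta:=\delta+2\sqrt{2\epsilon}$. By Uhlmann's theorem, Bob can recover the maximally entangled state with squared fidelity at least $(1-\eta/2)^2\ge1-\eta$. Finally, $d_B$ and $d_E$ are $n^{1/2+o(1)}$ by (1). ∎

## VII. Discussion

Smoothing of the Rényi entropy of order 2 can be carried out without a random hash function. For RM codes it gives the optimal key rate against quantum side information. It also shows that, at every fixed rate below the threshold, the exponents of secrecy and of decoding are determined by the codewords of minimum weight.

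The price for removing the seed is the speed of convergence. Universal hashing gives an error exponentially small in $n$. By the lower bound in (9), RM codes give $2^{-n^{1/2+o(1)}}$ whenever $\beta>0$.

Our results concern binary inputs, finite-dimensional outputs and a fixed gap to capacity. The hash function can be computed in $O(n\log n)$ operations, but we make no claim about the complexity of the decoders.

## Appendix A. Proof of Lemma 1

Let $0\le j\le r$, and let $f\in C$ have weight at most $n2^{-j-2}$. For $y=(y_1,\dots,y_j)\in(\mathbb F_2^m)^j$, consider the derivative
$$\partial_yf(x)=\sum_{S\subset\{1,\dots,j\}}f\Bigl(x+\sum_{i\in S}y_i\Bigr).$$
If $y$ is uniform, the argument of every term with $S\neq\emptyset$ is uniform. Hence $\Pr\{\partial_yf(x)\ne f(x)\}\le1/4$ for each $x$. By Hoeffding's inequality, the majority of $8m+1$ independent derivatives differs from $f(x)$ with probability less than $2^{-m}$. So $f$ is the pointwise majority of some $8m+1$ of its derivatives.

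A derivative vanishes if the $y_i$ are linearly dependent. Otherwise it is a polynomial of degree at most $r-j$ on the quotient of $\mathbb F_2^m$ by their span. Counting the possibilities gives
$$\log N(n2^{-j-2})\le9m\Bigl(m^2+\binom{m-j}{\le r-j}\Bigr). \tag{18}$$

Given $d\le w\le w_*$, take the largest $j$ with $w\le n2^{-j-2}$. Then $j\le r$, $2^{m-j}<8w$ and $j\ge\log(n/w_*)-3$. By (1) and Hoeffding's inequality, for large $m$,
$$\binom{m-j}{\le r-j}\le2^{m-j}e^{-(j+m-2r)^2/(2m)}\le8w\,m^{-3}.$$
Since $w\ge d=n^{1/2+o(1)}$, inequality (18) implies (2).

The sum in (3) is then at most $\sum_{w>v}(2^{1/m}z)^w$, which is at most $z^{v/2}$ for large $m$.

Finally, (18) with $j=r-3$ gives $\log N(2d)=O(m^4)$. The nonzero words of weight at most $2d$ contribute at most $N(2d)z^d$ to (4). By (3), the others contribute at most $z^d$. ∎

## Appendix B. Proof of Lemma 2

We say that $U$ has degree at most $t$ if $U_S=0$ for $|S|>t$. An operator $U$ acting on at most $t$ sites satisfies
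$$\|U\|\le\lambda^{-t/2}\|U\|_\theta . \tag{19}$$
We first prove an inequality of Bonami type. If $U$ and $V$ have degree at most $t$, then
$$\|UV\|_\theta\le(6/\sqrt\lambda)^t\|U\|_\theta\|V\|_\theta . \tag{20}$$

Put $u_S=\|U_S\|_\theta$ and $v_S=\|V_S\|_\theta$. By (19), $\|U_SV_{S'}\|_\theta\le\lambda^{-t/2}u_Sv_{S'}$. The product $U_SV_{S'}$ acts on $S\cup S'$, and it is annihilated by $\mathcal E_j$ whenever $j$ lies in exactly one of $S$ and $S'$. Hence its component at a set $Q$ vanishes unless $S\setminus Q=S'\setminus Q$ and $Q\subset S\cup S'$.

Group the terms according to $P=S\cap Q$ and $P'=S'\cap Q$, and apply the Cauchy–Schwarz inequality to the sum over $S\setminus Q$. With $a_P=\sum_{S\supset P}u_S^2$ and $b_{P}=\sum_{S\supset P}v_S^2$, we get
$$\|(UV)_Q\|_\theta\le\lambda^{-t/2}\sum_{P\cup P'=Q}\sqrt{a_Pb_{P'}} .$$
Only sets with $|Q|\le2t$ occur, so the sum has at most $9^t$ terms. Therefore
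$$\|UV\|_\theta^2\le(9/\lambda)^t\sum_{P}a_P\sum_{P'}b_{P'}\le(36/\lambda)^t\|U\|_\theta^2\|V\|^2_\theta,$$
which is (20).

Now put $Y=\sum_{|S|\le t}X_S$, which is Hermitian, and $U=\theta^{1/2}Y\theta^{-1/2}$. This conjugation commutes with every $\mathcal E_j$, so $U$ and $U^*$ have degree at most $t$. Direct calculation gives $\|U\|_\theta=\|Y\|_\theta$. Applying (19) to each component gives $\|U^*\|_\theta\le\lambda^{-t/2}\|Y\|_\theta$. By (20),
$$\|U^*U\|_\theta\le(6/\lambda)^t\|Y\|_\theta^2 .$$

The operator $\xi=\theta^{1/2}X\theta^{1/2}$ satisfies $0\le\xi\le\theta$ and $\mathrm{Tr}\,\xi\le\epsilon$. Two applications of the Cauchy–Schwarz inequality give
$$\begin{aligned}\|Y\|^2_\theta&=\mathrm{Tr}\,\theta YX=\mathrm{Tr}\,\xi U\le\epsilon^{3/4}\bigl(\mathrm{Tr}\,\xi(U^*U)^2\bigr)^{1/4}\\&\le\epsilon^{3/4}\|U^*U\|_\theta^{1/2}\le\epsilon^{3/4}(6/\lambda)^{t/2}\|Y\|_\theta .\end{aligned}$$
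Thus $\|Y\|_\theta^2\le(6/\lambda)^t\epsilon^{3/2}$. ∎

## Appendix C. Proof of Lemma 4

Let $(\sigma,Z)$ on $B$ be a dual channel of the source, with purification $|\psi\rangle$ and $D=\dim B$. Define two symmetric channels as follows.

- On $B'=B$, take $\sigma'=(1-\eta)\sigma+\eta I/D$ and $Z'=Z$. Here $\eta>0$ is so small that the capacity still exceeds $R$.
- On a qubit $B''$ with Pauli matrices $X''$ and $Z''$, take $\sigma''=(I+\kappa X'')/2$, where $0<\kappa<1$.

Let $|\psi'\rangle$ and $|\psi''\rangle$ be minimal purifications. They define the two dual sources. Property 1 holds by construction. By (5), $\gamma^2=\sqrt{1-\kappa^2}$, so property 2 holds.

Since $\chi>0$, the states $\sigma_0$ and $\sigma_1$ are distinct and hence linearly independent. Choose Hermitian operators $F_x$ with $\mathrm{Tr}\,F_x\sigma_y=\delta_{xy}$, and define
$$\Lambda(\xi)=\Bigl((1-\eta)\xi+\eta\frac{\mathrm{Tr}\,\xi}DI\Bigr)\otimes\frac I2+\frac\kappa2\sum_x(-1)^x(\mathrm{Tr}\,F_x\xi)\,\sigma'_x\otimes X'' .$$
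This map preserves the trace and sends $\sigma_x$ to $\sigma'_x\otimes\sigma''_x$. Its Choi matrix is Hermitian, and it is positive definite at $\kappa=0$. We fix $\kappa>0$ so small that $\Lambda$ is completely positive.

Put $\tilde Z=Z'\otimes Z''$, and replace $\Lambda$ by its average with $\xi\mapsto\tilde Z\Lambda(Z\xi Z)\tilde Z$. The images of $\sigma_0$ and $\sigma_1$ do not change, and the Choi matrix now commutes with $\tilde Z\otimes Z^{\mathsf T}$. A common eigenbasis gives Kraus operators $K_i$ and bits $b_i$ with
$$\tilde ZK_i=(-1)^{b_i}K_iZ .$$

The vector $\sum_iK_i|\psi\rangle\otimes|i\rangle$ purifies $\sigma'\otimes\sigma''$. Hence it equals $V(|\psi'\rangle\otimes|\psi''\rangle)$ for an isometry $V$ from $E'E''$ into $E$ and the register of $i$. Define the instrument
$$\mathcal D_b(\xi)=\sum_{i:\,b_i=b}\langle i|V\xi V^*|i\rangle .$$
For $c\in\mathbb F_2$, the image of $(\rho'_0+(-1)^c\rho'_1)\otimes(\rho''_0+(-1)^c\rho''_1)$ under $\mathcal D_0+(-1)^c\mathcal D_1$ is
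$$\sum_i(-1)^{cb_i}\,\mathrm{Tr}_B\,K_i^*\tilde Z^cK_i|\psi\rangle\langle\psi|=\mathrm{Tr}_B\,Z^c|\psi\rangle\langle\psi|=\rho_0+(-1)^c\rho_1 .$$
This is property 3. ∎

## References

[1] C. H. Bennett, G. Brassard, C. Crépeau and U. M. Maurer, "Generalized privacy amplification," *IEEE Trans. Inf. Theory*, 1995.

[2] R. Renner, *Security of Quantum Key Distribution*, Ph.D. thesis, ETH Zurich, 2005.

[3] M. Hayashi, "Tight exponential analysis of universally composable privacy amplification and its applications," arXiv:1010.1358; *IEEE Trans. Inf. Theory*, 2013.

[4] J. M. Renes, "Duality of channels and codes," *IEEE Trans. Inf. Theory*, 2018.

[5] A. Mandal and H. D. Pfister, "Reed–Muller codes on CQ channels via a new correlation bound for quantum observables," preprint, 2025.

[6] S. Kudekar, S. Kumar, M. Mondelli, H. D. Pfister, E. Şaşoğlu and R. Urbanke, "Reed–Muller codes achieve capacity on erasure channels," *IEEE Trans. Inf. Theory*, 2017.

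[7] G. Reeves and H. D. Pfister, "Reed–Muller codes on BMS channels achieve vanishing bit-error probability for all rates below capacity," *IEEE Trans. Inf. Theory*, 2024.

[8] E. Abbe and C. Sandon, "A proof that Reed–Muller codes achieve Shannon capacity on symmetric channels," *Proc. FOCS*, 2023.

[9] M. Pathegama and A. Barg, "Smoothing of binary codes, uniform distributions, and applications," *Entropy*, 2023.

[10] H. D. Pfister and G. Reeves, "Capacity on BMS channels via code symmetry and nesting," preprint, 2025.

[11] T. Kaufman, S. Lovett and E. Porat, "Weight distribution and list-decoding size of Reed–Muller codes," *IEEE Trans. Inf. Theory*, 2012.

[12] E. Abbe, A. Shpilka and A. Wigderson, "Reed–Muller codes for random erasures and errors," *IEEE Trans. Inf. Theory*, 2015.

[13] R. König, R. Renner and C. Schaffner, "The operational meaning of min- and max-entropy," *IEEE Trans. Inf. Theory*, 2009.

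[14] M. Tomamichel, R. Colbeck and R. Renner, "A fully quantum asymptotic equipartition property," *IEEE Trans. Inf. Theory*, 2009.

[15] J. Kahn, N. Linial and A. Samorodnitsky, "Inclusion-exclusion: exact and approximate," *Combinatorica*, 1996.

[16] A. Anshu and T. Metger, "Concentration bounds for quantum states and limitations on the QAOA from polynomial approximations," *Quantum*, 2023.

[17] C. A. Fuchs and C. M. Caves, "Mathematical techniques for quantum communication theory," *Open Syst. Inf. Dyn.*, 1995.

[18] M. Nussbaum and A. Szkoła, "The Chernoff lower bound for symmetric quantum hypothesis testing," *Ann. Statist.*, 2009.

[19] A. D. Wyner, "The wire-tap channel," *Bell Syst. Tech. J.*, 1975.

[20] I. Devetak, "The private classical capacity and quantum capacity of a quantum channel," *IEEE Trans. Inf. Theory*, 2005.

[21] A. M. Steane, "Quantum Reed–Muller codes," *IEEE Trans. Inf. Theory*, 1999.
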